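\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathrm{Mod}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\fix}{\mathrm{fix}}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\title{Random coverings of a surface and arithmetic representations of its mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a closed surface, orientable or not, whose genus exceeds an absolute constant. We show that almost all of its coverings with a large symmetric or finite simple group are classified, up to homeomorphism, by a homology class, and that the mapping class group acts arithmetically on their homology.
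\end{abstract}

\section{Introduction}

A finite covering of a closed surface $M$ gives a representation of a finite index subgroup of the mapping class group on the homology of the covering space. The basic question is whether its image is arithmetic. Looijenga \cite{Lo1} proved this for abelian coverings of orientable surfaces. Deniz and Singhof \cite{DS} proved it for certain abelian coverings of non-orientable surfaces, and they proposed groups with a symmetric factor as the next case. For large non-abelian groups, arithmeticity is known for coverings of orientable surfaces that are built in a special way \cite{GLLM,Lo2}, on the model of the redundant presentations of Grunewald and Lubotzky \cite{GL}. We show that a \emph{random} covering of a fixed surface can already be built in this way, and we determine the orbits of the mapping class group on almost all coverings.

\medskip
We say that $M$ \emph{has $g$ handles} if it is $\varSigma_g$, $N_{2g+1}$ or $N_{2g+2}$. Let $\pi$ be its fundamental group and $w:\pi\to\{\pm1\}$ the orientation character. Let $\M_*(M)$ be the group of mapping classes that fix pointwise a disk around the base point.

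A finite group $G$ is \emph{admissible} if $K:=[G,G]$ is a non-abelian simple group and $G/K$ can be generated by three elements. Examples are the non-abelian simple groups and, for $d\ge5$, the symmetric group $\mathfrak S_d$ and its products with two cyclic groups. A homomorphism $v:\pi\to G$ is \emph{$k$-redundant} if its image contains $K$ and $v$ is trivial on an orientable subsurface of genus $k$ with one boundary component.

Let $G_v$ be the image of $(v,w)$ in $G\times\{\pm1\}$, and let $[v]\in H_2(G_v;\Z^w)$ be the image of the fundamental class. The stabilizer $\Gamma(v)\subseteq\M_*(M)$ of $v$ acts on the homology of the $G_v$-covering $\tilde M$, which is an orientable surface. Let $\mathbf S_v$ be the commutator subgroup of the identity component of the centralizer of $G_v$ in $\Sp(H_1(\tilde M;\Q))$.

\medskip
\textbf{Theorem.}
\emph{There are absolute constants $g_0$ and $k_0$ with the following properties. Let $M$ be a closed surface with $g\ge g_0$ handles, and let $G$ be an admissible group.}
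\begin{itemize}
\item[(a)] \emph{The proportion of $k_0$-redundant elements in $\Hom(\pi,G)$ tends to $1$ as $|K|\to\infty$, uniformly in $M$.}
\item[(b)] \emph{If $|K|$ exceeds an absolute constant, two $k_0$-redundant homomorphisms $v,v'$ lie in the same $\M_*(M)$-orbit if and only if $G_v=G_{v'}$ and $[v]=[v']$.}
\item[(c)] \emph{If $v$ is $k_0$-redundant, the image of $\Gamma(v)$ contains a subgroup of finite index of $\mathbf S_v(\Z)$.}
\end{itemize}

The point is that $g_0$ does not depend on $G$. We record two special cases.

\begin{cor}\label{degree}
Let $M$ have $g\ge g_0$ handles and choose $v\in\Hom(\pi,\mathfrak S_d)$ uniformly at random. Let $M_v$ be the associated $d$-sheeted covering, and let $P$ be the kernel of $H_1(M_v;\Z)/\mathrm{torsion}\to H_1(M;\Q)$. With probability tending to $1$ as $d\to\infty$, the image of $\Gamma(v)$ has finite index
\begin{itemize}
\item in $\Sp(P)$, with $P$ of rank $(2g-2)(d-1)$, if $M=\varSigma_g$;
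\item in $\GL(P)$, with $P$ of rank $(n-2)(d-1)$, if $M=N_n$.
\end{itemize}
\end{cor}

\begin{cor}\label{simple}
Let $M$ have $g\ge g_0$ handles. Put $R=\Z$ if $M$ is orientable and $R=\Z/2$ otherwise. For a non-abelian finite simple group $K$, there is an invariant subset of $\Hom(\pi,K)$, of proportion tending to $1$ as $|K|\to\infty$, on which $v_*[M]\in H_2(K;R)$ is a complete invariant of the $\M_*(M)$-orbit.
\end{cor}

Let us compare this with earlier work. Livingston \cite{Li} showed that the homology class classifies coverings of orientable surfaces after adding handles. Dunfield and Thurston \cite{DT} deduced that it classifies the orbits when the genus is large in terms of $G$. Landesman, Litt and Sawin \cite{LLS} determined the Zariski closure of the image of $\Gamma(v)$, again for genus large in terms of $G$. For random coverings, Klukowski and Markovi\'c \cite{KM} studied the weaker property that there are no non-zero finite orbits in homology. The new assertions of our theorem are (a) and (b). Part (c) follows the method of \cite{GL,GLLM,Lo2} and is known for orientable $M$; we include a short proof for both cases.

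\medskip
Classifying the orbits in fixed genus is the analogue for surfaces of Wiegold's problem on generating tuples of simple groups; see \cite{Lu}. For free groups there is one orbit containing almost all tuples \cite{Pa}, because a generator may be multiplied by any word in the others. On a surface this move does not exist. Moreover, an exceptional set is unavoidable in (a). Funar and Lochak \cite{FL} constructed infinitely many characteristic simple quotients of surface groups, and such a quotient kills no non-separating simple loop. We do not decide whether the exceptional coverings have arithmetic image, and we do not compute $g_0$.

\medskip
As in the work of Goldman \cite{Go} and of Bourgain, Gamburd and Sarnak \cite{BGS}, we move along orbits by powers of Dehn twists. We also use a device familiar from diameter bounds for permutation groups \cite{BBS}: a power of an element may lie in a very small conjugacy class. Averaging over the twists on a bounded number of handles equidistributes the value of $v$ on a simple loop. This is accurate enough to find loops for which a power of the value is a prescribed element $t$ of a small class. Twisting along them multiplies an entry of a further handle by $t$, while the other handles stay almost uniformly distributed. Repeating the step makes the further handle trivial. To treat all simple groups we use their classification and known character bounds.

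\medskip
Section \ref{setting} collects the topological facts and proves (c). In section \ref{explicit} we write down the automorphisms of $\pi$ that we need and prove the equidistribution result. Section \ref{estimates} contains the estimates for simple groups. Section \ref{proof} completes the proof.

\section{Coverings and their representations}\label{setting}

\subsection{The general setting}

We use the presentation
\[\pi=\langle a_1,b_1,\dots,a_g,b_g,c_1,\dots,c_e\mid [a_1,b_1]\cdots[a_g,b_g]\,c_1^2\cdots c_e^2=1\rangle\]
with $e\in\{0,1,2\}$ and $[a,b]=aba^{-1}b^{-1}$. A homomorphism $v$ is written as a tuple $(p_1,\dots,p_g,c)$, where $p_i$ is the \emph{pair} $(v(a_i),v(b_i))$ and $c$ lists the $v(c_i)$. The pair $(1,1)$ is called \emph{trivial}. Tuples in the same orbit are called \emph{equivalent}. By the classification of surfaces, a $k$-redundant tuple is equivalent to one that begins with $k$ trivial pairs.

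Let $\MM_m$ be the mapping class group of the orientable surface of genus $m$ with one boundary component. It is the group of automorphisms of the free group on $a_1,b_1,\dots,a_m,b_m$ that fix $\prod[a_i,b_i]$, and it acts on any string of $m$ consecutive pairs. We need the following standard facts; see \cite{FM} for the orientable ones.

\begin{itemize}
\item[(F1)] A trivial pair can be moved to any place without changing the other pairs.
\item[(F2)] If $G$ is admissible, any string of $m\geq3$ pairs in $G$ is $\MM_m$-equivalent to one whose first $m-3$ pairs lie in $K$. Indeed, the induced map to $G/K$ factors through three integral linear forms on $\Z^{2m}$, and $\MM_m$ maps onto $\Sp(2m,\Z)$.
\item[(F3)] For $g\ge3$, the group $\M_*(M)$ is generated by the copies of $\MM_2$ on adjacent handles and the mapping class group of the subsurface formed by the last two handles and the $e$ crosscaps.
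\end{itemize}

For $e>0$, (F3) is seen as follows. View $M$ minus the base disk as a disk with a row of crosscaps. By \cite{St}, its mapping class group is generated by the twists along the chain of curves through two adjacent crosscaps, together with two elements supported around the first four crosscaps. Take for the $g$ handles a neighbourhood of the last $2g$ curves of the chain, joined to the boundary. The last $2g-4$ curves fill $g-2$ of these handles, and every generator not in $\MM_g$ is supported away from them.

\subsection{Adding and changing handles}

Let $Y\subseteq M$ be a one-holed torus or Klein bottle with complement $Z$. Let $a$ be a two-sided non-separating curve in $Y$ and $b$ a loop in $Y$ meeting it once. Cut along $a$, drag one of the two new boundary circles along a loop $u$ in $Z$, and glue again. Modulo the normal closure of $a$, the resulting homeomorphism is the identity on $\pi_1(Z)$ and sends $b$ to $bu$. If $u$ is two-sided, it is a homeomorphism of $M$ that we call the \emph{push along $u$}. If $u$ is one-sided, it identifies $M$ with the surface in which $Y$ is changed from a torus to a Klein bottle or conversely. In particular:

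\begin{itemize}
\item[(F4)] A pair $(1,b)$ may be replaced by $(1,b\,v(u))$, where $u$ is any two-sided loop outside its handle, without changing the other entries.
\end{itemize}

The next lemma is Livingston's theorem \cite{Li} (see also \cite{DT}), with the orientation character taken into account.

\begin{lemma}\label{stable}
If $G_v=G_{v'}$ and $[v]=[v']$, then $v$ and $v'$ become equivalent after the same number of trivial pairs is added to both.
\end{lemma}

\begin{proof}
Consider bordism of manifolds over $BG_v$ whose orientation system is identified with the pull-back of $\Z^w$. The oriented bordism groups of a point vanish in degrees $1$ and $2$, so this bordism group in degree $2$ is $H_2(G_v;\Z^w)$. Hence there is a connected bordism $W$ between $v$ and $v'$. Since $\pi$ maps onto $G_v$, the base points can be joined by an embedded arc with null-homotopic image in $BG_v$.

Away from this arc, build $W$ from one end by $1$-handles followed by $2$-handles. The middle surface arises from either end by attaching tubes whose meridians have trivial image in $G_v$. Each tube gives a one-holed torus or Klein bottle $Y$ as above, with $a$ the meridian. By dragging along a suitable $u$ we make the image of $b$ in $G_v$ trivial as well. Then $b$ is two-sided, so $Y$ is a torus and carries a trivial pair.
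\end{proof}

\subsection{Redundant coverings}

We use the following theorem of Raghunathan and Venkataramana, which extends results of Vaserstein and Tits; see \cite{Ve}. Let $\mathbf G$ be a connected almost $\Q$-simple group of $\Q$-rank at least $2$, and let $\mathbf N^\pm$ be the unipotent radicals of two opposite proper parabolic $\Q$-subgroups. Then any finite index subgroups of $\mathbf N^+(\Z)$ and $\mathbf N^-(\Z)$ together generate a finite index subgroup of $\mathbf G(\Z)$.

\begin{prop}\label{arith}
If $v$ is $3$-redundant, the image of $\Gamma(v)$ contains a subgroup of finite index of $\mathbf S_v(\Z)$.
\end{prop}

\begin{proof}
Put $H=H_1(\tilde M;\Q)$ and write $H\otimes\C=\bigoplus U\otimes H_U$, where $U$ runs through the irreducible representations of $G_v$. The intersection form pairs the summand of $U$ with that of $U^*\otimes w$. So $\mathbf S_v(\C)$ has one factor $\SL(H_U)$ for each set $\{U,U^*\otimes w\}$ with two elements, and a factor $\Sp(H_U)$ or $\SO(H_U)$ for each $U\cong U^*\otimes w$.

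Let $Y$ be one of three disjoint handles on which $v$ is trivial. The lifts of its curves $a$ and $b$ span isotropic subspaces $E$ and $F$, which are dual to each other and free of rank one over $\Q[G_v]$. We have $H=E\oplus H'\oplus F$, where $H'=(E\oplus F)^\perp$ is spanned by the classes $\tilde u$ of lifts of loops $u\in\ker(v,w)$ outside $Y$.

The cocharacter with weights $1,0,-1$ on $E,H',F$ defines opposite parabolic $\Q$-subgroups of $\mathbf S_v$, proper in each simple factor. Let $\mathbf N^\pm$ be their unipotent radicals. The other two handles show that every $\Q$-simple factor has $\Q$-rank at least $2$, and that every $U$ occurs in $H'$. The group $\mathbf N^+$ consists of the equivariant symplectic maps that are trivial on $E$, $E^\perp/E$ and $H/E^\perp$. As the middle block is non-zero in each classical factor, its abelianization is $\Hom_{G_v}(F,H')=H'$.

For $u$ as above, the push along $u$ lies in $\Gamma(v)$. Modulo $E$, it fixes $H'$ and sends $\tilde b$ to $\tilde b+\tilde u$. So it acts by an element of $\mathbf N^+(\Z)$ with image $\tilde u$ in the abelianization. These elements therefore generate a finite index subgroup of $\mathbf N^+(\Z)$. Exchanging $a$ and $b$ gives the same for $\mathbf N^-$. Now apply the quoted theorem to each $\Q$-simple factor.
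\end{proof}

\section{Explicit automorphisms and equidistribution}\label{explicit}

We use the notation of \cite{DS} for the standard Dehn twists, and list only the generators that are moved. With $z_i:=b_ia_i^{-1}b_i^{-1}$ and $w_i:=z_ia_{i+1}$, they are
\begin{align*}
R_i&:\ b_i\mapsto b_ia_i\,, \qquad\qquad S_i:\ a_i\mapsto a_ib_i^{-1}\,,\\
T_i&:\ b_i\mapsto w_i^{-1}b_i\,,\quad a_{i+1}\mapsto w_i^{-1}a_{i+1}w_i\,,\quad b_{i+1}\mapsto b_{i+1}w_i\,.
\end{align*}
Note that $T_i$ fixes $w_i$. We also need
\[J_i:\ a_i\mapsto b_i^{-1},\quad b_i\mapsto b_ia_ib_i^{-1}\,,\]
which fixes $[a_i,b_i]$. The automorphism $J_{i+1}R_i^{-1}T_i$ fixes $a_i$ and sends $b_i$ to $b_{i+1}b_i$. Composing these for $i=1,\dots,l-1$ gives $\varphi\in\MM_l$ with
\begin{equation}\label{phi}
\varphi(a_1)=a_1\,,\qquad \varphi(b_1)=b_l\cdots b_2b_1\,.
\end{equation}

In the rest of this section, $K$ is any non-trivial finite group. For $a\in K$ and an irreducible character $\chi$, let $\fix(a,\chi)$ be the dimension of the fixed space of $a$ divided by $\chi(1)$. This is the mean of $\chi/\chi(1)$ over $\langle a\rangle$. For a non-empty union $A$ of conjugacy classes, put
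\[\delta(A):=\max_{\chi\ne1}\ \frac1{|A|}\sum_{a\in A}\fix(a,\chi)\,.\]
Means $\E$ and norms refer to uniform probability measures unless stated otherwise.

\begin{lemma}\label{average}
Let $x_1,\dots,x_j$ be uniform in $K$ and $y_1,\dots,y_j$ uniform in $A$, all independent. Let $f:K\to\R$ have mean $0$, and let $\bar f$ be the mean of $f(x_1y_1^{m_1}\cdots x_jy_j^{m_j})$ over all exponents $m_i$ modulo $|K|$. Then $\E\,\bar f^{\,2}\le\delta(A)^j\,\|f\|_2^2$.
\end{lemma}

\begin{proof}
Take two independent systems of exponents $m_i,m_i'$, and put $u_i=x_iy_i^{m_i}$ and $r_i=y_i^{m_i'-m_i}$. These $2j$ elements are independent. The $u_i$ are uniform, and the $r_i$ have a common law $\nu$ that is invariant under conjugation. We have
\[u_1r_1\cdots u_jr_j=(u_1\cdots u_j)\,r_1'\cdots r_j'\,,\]
where $r_i'$ is the conjugate of $r_i$ by $u_{i+1}\cdots u_j$. Given the $u_i$, the $r_i'$ are again independent with law $\nu$. Hence $\E\bar f^{\,2}=\langle f,\mathcal C^jf\rangle$, where $\mathcal C$ is convolution with $\nu$. On the isotypical component of $\chi$, the operator $\mathcal C$ is multiplication by the mean of $\fix(a,\chi)$ over $A$.
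\end{proof}

We regard an element of the free group on $a_1,\dots,b_h$ as a function $K^{2h}\to K$. Let $\Pi$ be the operator that averages real functions on $K^{2h}$ over the orbits of $\MM_h$. It does not increase $L^1$-norms.

The next result applies Lemma \ref{average} twice. One family of twists makes certain loops take values in $A$ with the expected frequency. The twists along those loops then give a much finer equidistribution.

\begin{prop}\label{equi}
Let $h=jl$, let $\alpha=|A|/|K|$, and put
\[\eta:=\big((1+\delta(K)^{l-1}/\alpha)^j-1\big)^{1/2}.\]
Then every $f:K\to[0,\infty)$ with mean $1$ satisfies
\[\|\Pi(f(z_h))-1\|_1\ \le\ 2\eta+\delta(A)^{j/2}\,\|f\|_2\,.\]
\end{prop}

\begin{proof}
Divide the handles into $j$ consecutive blocks of length $l$. Let $x_i$ be the first $a$-generator of the $i$-th block, and let $y_i$ be the product of its $b$-generators in decreasing order. The functions $x_1,y_1,\dots,x_j,y_j$ are independent and uniform. Both $x:=x_1\cdots x_j$ and $z_h$ are non-separating simple loops, so an element of $\MM_h$ takes $z_h$ to $x^{\pm1}$. After composing $f$ with inversion if necessary, we may therefore replace $z_h$ by $x$. Put
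\[\psi:=\prod_{i=1}^j \frac{1_A(y_i)}{\alpha}\,.\]

Let $\psi'$ be the average of $\psi$ over the group generated by those twists $R_m$ for which $m$ is not first in its block. It is a product of $j$ independent factors of mean $1$. By Lemma \ref{average}, applied with $K$ in place of $A$, each factor has variance at most $\delta(K)^{l-1}/\alpha$. Hence $\|\psi'-1\|_2\le\eta$, and so
\begin{equation}\label{e1}
\|\Pi\psi-1\|_1\le\eta\,.
\end{equation}
These twists fix $x$, and $\psi'$ is independent of $x$. Thus
\begin{equation}\label{e2}
\|\Pi(f(x)\psi)-\Pi(f(x))\|_1\le\|f(x)(\psi'-1)\|_1\le\eta\,.
\end{equation}

By \eqref{phi}, the $i$-th block supports a conjugate of $S_1$ that fixes $y_i$ and sends $x_i$ to $x_iy_i^{-1}$. These $j$ automorphisms commute and fix $\psi$. Let $\bar f$ be the average of $f(x)-1$ over the group they generate. For the probability measure with density $\psi$, the $x_i$ are uniform in $K$ and the $y_i$ are uniform in $A$, all independently. So Lemma \ref{average} and the Cauchy--Schwarz inequality give
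\begin{equation}\label{e3}
\|\Pi(f(x)\psi)-\Pi\psi\|_1\le\|\psi\bar f\|_1\le\delta(A)^{j/2}\|f\|_2\,.
\end{equation}
Add \eqref{e1}, \eqref{e2} and \eqref{e3}.
\end{proof}

\section{Estimates for finite simple groups}\label{estimates}

In this section $c$ and $C$ denote positive absolute constants, which may change from line to line.

\begin{prop}\label{data}
For every non-abelian finite simple group $K$ of sufficiently large order there are numbers $1<\lambda\le\Delta$ with $\log|K|\le\lambda^C$, a union $A$ of conjugacy classes, and an element $t\ne1$, such that:
\begin{itemize}
\item[(i)] $\delta(K)\le\lambda^{-c}$;
\item[(ii)] $|A|/|K|\ge\lambda^{-C}$ and $\delta(A)\le\Delta^{-c}$;
\item[(iii)] the proportion of $x\in K$ with $t\in\langle x\rangle$ is at least $\Delta^{-C}$.
\end{itemize}
\end{prop}

Note that $\lambda\to\infty$ as $|K|\to\infty$. The proof uses the following published results. For a group of Lie type, $r$ is the rank of the algebraic group and $q$ is the field parameter. For Suzuki and Ree groups, $q$ is the square root of the size of the field.

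\begin{itemize}
\item If $\sigma\in\mathfrak S_d$ has at most $\sqrt d$ fixed points, then $|\chi(\sigma)|\le\chi(1)^{3/4+o(1)}$ for all irreducible $\chi$, as $d\to\infty$ \cite{LaSh}.
\item For simple $K$ of Lie type, all irreducible $\chi\ne1$ satisfy $\chi(1)\ge q^{cr}$ \cite{LaSe}. Moreover, by \cite[Theorem A]{LT},
\begin{equation}\label{LT}
|\chi(x)|\le\chi(1)^{1-c\log|x^K|/\log|K|}\qquad(x\in K).
\end{equation}
\item In a simply connected finite group of Lie type, the proportion of elements that are not regular semisimple is at most $C/q$ \cite{GuL}.
\end{itemize}

\begin{proof}
The operator $B=\frac1N\sum_{m=0}^{N-1}a^m$ is the identity on the fixed space of $a$. So the dimension of that space is at most the trace of $BB^*$, and
\begin{equation}\label{fix}
\fix(a,\chi)\le\frac1N+\max_{0<m<N}\frac{|\chi(a^m)|}{\chi(1)}\,.
\end{equation}

\emph{Alternating groups.} Let $K=\mathfrak A_d$, $\lambda=\Delta=d$ and $A=K$. For random $a\in\mathfrak S_d$, the expected number of fixed points of $a^m$ is at most $m$. Take $N=\lceil d^{1/8}\rceil$. Outside a set of proportion $Cd^{-1/4}$, every $a^m$ with $0<m<N$ has at most $\sqrt d$ fixed points. Non-linear characters of $\mathfrak S_d$ have degree at least $d-1$, so by \eqref{fix} the mean of $\fix(a,\chi)$ over $K$ is at most $d^{-c}$ for each of them. Every non-trivial irreducible representation of $K$ is contained in such a representation of at most twice its dimension. This proves (i) and (ii).

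Let $t$ be a $3$-cycle. Multiply it by a disjoint cycle whose length is at least $d-8$ and prime to $6$. The product has a centralizer of order at most $Cd$, and $t$ is one of its powers. As $t$ has at most $d^3$ conjugates, (iii) follows.

\medskip
\emph{A bound for all groups of Lie type.} We claim that
\begin{equation}\label{qbound}
\delta(K)\le Cq^{-c}.
\end{equation}
A non-trivial conjugacy class has at least $q^{cr}$ elements, since it carries a non-trivial permutation representation. Also $|K|\le q^{Cr^2}$. So \eqref{LT} gives $|\chi(x)|/\chi(1)\le q^{-c}$ for $x\ne1$ and $\chi\neq1$.

Pass to the simply connected group, whose centre has order at most $2^r$. A maximal torus has at least $(q-1)^r$ rational points, and at most $(2m)^r$ of them have central $m$-th power. Each regular semisimple element lies in a rational maximal torus, and the orders of all these finite tori add up to the order of the group. Take $N=\lceil q^{1/4}\rceil$. It follows that the proportion of elements of $K$ of order less than $N$ is at most $Cq^{-1/2}$. Now \eqref{fix} gives \eqref{qbound}.

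If the rank is bounded, then $|K|\le q^C$. We take $\lambda=\Delta=q$, $A=K$ and any $t\ne1$.

\medskip
\emph{Classical groups of large rank.} Let $K$ be the central quotient of one of the groups $\hat K=\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Omega_n^\epsilon(q)$, with $n$ larger than a suitable absolute constant. The natural module is $V=\F_Q^n$, where $Q=q^2$ in the unitary case and $Q=q$ otherwise. Put $\lambda=nQ$ and $\Delta=Q^n$.

Call $x\in\hat K$ \emph{spread} if all its eigenspaces over $\bar\F_Q$ have dimension at most $n/20$. The algebra of matrices commuting with $x$ then has dimension at most $n^2/20$. Since $|K|\ge Q^{n^2/3}$, the class of $x$ in $K$ has at least $|K|^{1/2}$ elements. By \eqref{LT},
\begin{equation}\label{spread}
|\chi(x)|/\chi(1)\le\Delta^{-c}\qquad(x\text{ spread},\ \chi\ne1).
\end{equation}

To prove (i), put $N=\lfloor n/4000\rfloor$ and $s=20N$. Fix $\xi\in V\smallsetminus\{0\}$, choose $a\in\hat K$ at random, and reveal $a\xi,a^2\xi,\dots$ in turn. Suppose that $\xi,\dots,a^i\xi$ are independent, with $i<s$. The next vector is uniformly distributed on a set whose size is that of the orbit of $a^i\xi$ under the pointwise stabilizer of the earlier vectors.

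This orbit has at least $Q^{n-3s}$ elements. That is clear for $\SL_n$. In the other cases, choose a non-degenerate subspace of dimension at least $n-2s$ orthogonal to $\xi,\dots,a^i\xi$. By Witt's theorem, the orbit under the stabilizer in the full isometry group contains $a^i\xi+\zeta$ for every singular vector $\zeta$ of this subspace. There are at least $Q^{n-2s-3}$ such vectors, and $\hat K$ has index at most $4Q$ in the isometry group.

Thus $\xi,\dots,a^s\xi$ are dependent with probability at most $sQ^{4s-n}$. So the expected number of vectors lying in an $a$-invariant subspace of dimension at most $s$ is at most $Q^{n/40}$. Now suppose that $a^m$ is not spread for some $0<m<N$. The offending eigenvalue has a minimal polynomial $\mu$ over $\F_Q$ of degree less than $20$. Then $\ker\mu(a^m)$ supplies more than $Q^{n/20}$ such vectors. This has probability at most $Q^{-n/40}$. By \eqref{fix} and \eqref{spread}, we get $\delta(K)\le C/n$. Together with \eqref{qbound}, this proves (i).

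For (ii), write $V=W\oplus W'\oplus V_0$ with $\dim V_0\in\{8,9\}$. In the linear case take $W'=0$. Otherwise take $W$ and $W'$ to be dual totally singular subspaces with orthogonal complement $V_0$. With $m=\dim W$, this embeds $\SL_m(Q)$ in $\hat K$, acting trivially on $V_0$. Let $T\subseteq\SL_m(Q)$ be the group of elements of norm $1$ in $\F_{Q^m}$. It is cyclic of order at least $Q^{m-1}$. Let $A$ be the image in $K$ of the set of all conjugates of generators of $T$.

An element of $T$ lying in no proper subfield has $m$ distinct eigenvalues on $W$, so it is spread. At most $2Q^{m/2}$ elements lie in proper subfields. Hence \eqref{spread} gives $\delta(A)\le\Delta^{-c}$.

Let $x$ generate $T$. Its eigenvalues on $W$ and on $W'$ are different. Otherwise a field automorphism would invert $x$, and $x$ would have order at most $Q^{m/2}+1$. An element of the centralizer of $x$ in $\hat K$ therefore preserves the decomposition of $V$, and is determined by its restrictions to $W$ and $V_0$. So this centralizer has order at most $Q^{m+81}$. The group $T$ has at least $c|T|/\log|T|$ generators, and at most $n$ of them lie in one conjugacy class. Hence $|A|/|K|\ge\lambda^{-C}$.

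For (iii), let $t\ne1$ be a unipotent element of $\hat K$ supported on $V_0$. It commutes with $x$ and has order prime to that of $x$, so it is a power of $xt$. The centralizer of $xt$ has order at most $Q^{m+81}$. Since $t-1$ has rank at most $9$, the element $t$ has at most $Q^{18n}$ conjugates. This gives (iii) in $\hat K$, hence in $K$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

Both (a) and (b) rest on the following lemma. It says that a bounded number of random handles can absorb any given ones.

\begin{lemma}\label{key}
There is an absolute constant $h$, and there are numbers $\varepsilon(K)$ tending to $0$ as $|K|\to\infty$, with the following property. Let $K$ be a non-abelian finite simple group and $y$ any string of $k$ pairs in $K$. Then, for a proportion at least $1-k\varepsilon(K)$ of all $s\in K^{2h}$, the string $(s,y)$ is $\MM_{h+k}$-equivalent to one that ends with $k$ trivial pairs.
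\end{lemma}

We first deduce the theorem, with
\[k_0:=6h+13\,,\qquad g_0:=h+k_0+5\,.\]
Part (c) is Proposition \ref{arith}.

\medskip
\emph{Proof of (a).} Put $m=h+k_0$. Fix the induced homomorphism $\pi\to G/K$. By (F2), we may assume that it is trivial on the first $m+2$ handles. Fix also the values of $v$ on all later generators. The first $m+2$ pairs then range over all strings in $K$ whose product of commutators is a given element of $K$.

By the formula of Frobenius, the number of ways to write $x\in K$ as a product of two commutators is
\[|K|^3\sum_\chi\frac{\chi(x)}{\chi(1)^3}=|K|^3\,(1+o(1))\,,\]
uniformly in $x$, because $\sum_{\chi\ne1}\chi(1)^{-2}\to0$ \cite{LS3}. So the distribution of the first $m$ pairs has density $1+o(1)$ with respect to the uniform one. By Lemma \ref{key}, with probability $1-o(1)$ they are equivalent to a string with $k_0$ trivial pairs. With probability $1-o(1)$, the first pair generates $K$ \cite{LS1}. \hfill$\Box$

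\medskip
\emph{Proof of (b).} The condition is clearly necessary. For the converse, assume that $(2h+1)\varepsilon(K)<1$. Lemma \ref{stable} gives an equivalence on a surface of uncontrolled genus, and we shall carry it out inside $M$.

Let $G'$ be the kernel of $w$ on $G_v$, viewed as a subgroup of $G$. It contains $K$, and all pairs below lie in $G'$. Since $K$ is generated by two elements, $G'$ has five generators $\gamma_1,\dots,\gamma_5$. For a string $y$ of at most $g-5$ pairs, write
\[\langle y\mid c\rangle:=\big((1,\gamma_1),\dots,(1,\gamma_5),\,y,\,(1,1),\dots,(1,1),\,c\big),\]
filled up to $g$ pairs. Call the added trivial pairs \emph{spare}. By (F1) and (F4), a tuple $((1,1),\dots,(1,1),y,c)$ with image $G_v$ that begins with $k_0$ trivial pairs is equivalent to $\langle y\mid c\rangle$.

\smallskip
A \emph{compression} of a string $y$ is a string $y'$ of at most $2h+3$ pairs, and no longer than $y$, with the following property: whenever $\langle\dots,y,\dots\mid c\rangle$ has at least $2h$ spare pairs, it is equivalent to $\langle\dots,y',\dots\mid c\rangle$.

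\smallskip
\emph{Claim. Every string $y$ of at most $2h+4$ pairs in $G'$ has a compression with the same product of commutators.}

\smallskip
We may assume that $y$ has length $2h+4$. By (F2), we may also assume that $y=(y^0,y^1)$, where $y^0$ consists of $2h+1$ pairs in $K$. By Lemma \ref{key}, there are $s,s'\in K^{2h}$ such that $(s,y^0)$ is equivalent to $s'$ followed by trivial pairs.

Let $\bar s$ be the mirror image of $s$, obtained by listing its $2h$ entries in reverse order. Let $X$ be the surface that carries $s$. The string $(\bar s,s)$ describes the double of $X$, and the homomorphism extends over the handlebody $X\times[0,1]$. So $(\bar s,s)$ is $\MM_{2h}$-equivalent to a string of pairs of the form $(1,b)$. By (F4), using the first five pairs, we can therefore turn $2h$ spare pairs placed in front of $y$ into $(\bar s,s)$. It follows that $(\bar s,s',y^1)$ is a compression of $y$. This proves the claim.

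\smallskip
Now let $u=(p_1,\dots,p_N,c)$ be a homomorphism with $G_u=G_v$ on the surface obtained from $M$ by adding any number of handles. Starting from empty strings $\ell_0$ and $r_{N+1}$, choose successively
\[\text{a compression }\ell_i\text{ of }(\ell_{i-1},p_i)\,,\qquad\text{a compression }r_i\text{ of }(p_i,r_{i+1})\,.\]
The strings below have at most $4h+8$ pairs. Since $g\ge6h+13$, there are always $2h$ spare pairs. We have
\[\langle \ell_{i-1},r_i\mid c\rangle\sim\langle \ell_{i-1},p_i,r_{i+1}\mid c\rangle\sim\langle \ell_i,r_{i+1}\mid c\rangle\,,\]
so all these tuples lie in a single $\M_*(M)$-orbit $O(u)$. It contains $\langle r_1\mid c\rangle$, which does not involve the $\ell_i$. It also contains $\langle \ell_N\mid c\rangle$, which does not involve the $r_i$. Hence $O(u)$ is independent of all choices.

The orbit $O(u)$ also contains
\[\langle \ell_{i-1},p_i,p_{i+1},r_{i+2}\mid c\rangle\qquad\text{and}\qquad\langle \ell_{N-2},p_{N-1},p_N\mid c\rangle\,.\]
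The first shows that $O(u)$ is unchanged when $\MM_2$ acts on $(p_i,p_{i+1})$, because the same $\ell_{i-1}$ and $r_{i+2}$ can be used afterwards. The second shows the same for mapping classes acting on $(p_{N-1},p_N,c)$. By (F3), $O(u)$ depends only on the equivalence class of $u$.

Finally, we may assume that $v$ and $v'$ begin with $k_0$ trivial pairs. Let $u$ be $v$ preceded by further trivial pairs. Take $\ell_i$ empty along the initial trivial pairs. The remaining compressions from the left can be performed inside $M$, since $k_0-5\ge2h$. Hence $v\in O(u)$, and likewise for $v'$. Lemma \ref{stable} finishes the proof. \hfill$\Box$

\medskip
\emph{Proof of the corollaries.} In Corollary \ref{degree}, $P\otimes\Q=H_1(M;U)$, where $U$ is the standard representation of dimension $d-1$. If $v$ is $k_0$-redundant and $d$ is large, $U$ is a rational, absolutely irreducible, orthogonal representation of $G_v$. The rank of $P$ is then given by the Euler characteristic. If $M$ is orientable, the corresponding factor of $\mathbf S_v$ is $\Sp(P\otimes\Q)$. Otherwise $U\otimes w\not\cong U$, and the factor is $\SL(P\otimes\Q)$. Apply (a) and (c).

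Corollary \ref{simple} follows from (a) and (b). If $M$ is non-orientable, then $G_v=K\times\{\pm1\}$. The bordism group in Lemma \ref{stable} is then the unoriented bordism group $H_2(K;\Z/2)\oplus\Z/2$ of $BK$, and the second coordinate depends only on $M$. \hfill$\Box$

\medskip
\emph{Proof of Lemma \ref{key}.} We may assume that $|K|$ is large. Take $\lambda,\Delta,A,t$ and fixed constants $c,C$ from Proposition \ref{data}. Choose integers $j$ and $l$ with
\[cj\ge3C+2\,,\qquad c(l-1)\ge3C+2\,,\]
and put $h=jl$. By Proposition \ref{equi}, every $f\ge0$ on $K$ with mean $1$ and $\|f\|_2^2\le\Delta^C$ satisfies
\begin{equation}\label{theta}
\|\Pi(f(z_h))-1\|_1\le\theta\,,\qquad\text{where }\theta=O(\lambda^{-C-1})\,.
\end{equation}

Let $F$ be the indicator function of the strings in $K^{2(h+k)}$ that are equivalent to one ending with $k$ trivial pairs. Put
\[\Phi(y):=\E_s\,F(s,y)\qquad(y\in K^{2k}).\]
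The function $\Phi$ is $\MM_k$-invariant and equals $1$ on the trivial string. Let $(a,b)$ be the first pair of $y$, and let $\tau$ be any conjugate of $t$. Let $y'$ arise from $y$ by
\[(a,b)\longmapsto(a',b'):=(\tau^{-1}a\tau,\;b\tau)\,.\]
We claim that
\begin{equation}\label{step}
|\Phi(y)-\Phi(y')|\le2\theta\,.
\end{equation}

Let $X_a$ be the set of $s\in K^{2h}$ with $\tau\in\langle z_h(s)\,a\rangle$. Let $f$ be the indicator function of $\{x\in K\mid\tau\in\langle xa\rangle\}$, scaled to have mean $1$. By Proposition \ref{data}(iii), $\|f\|_2^2\le\Delta^C$. As $F(\cdot,y)$ is $\MM_h$-invariant and takes values in $[0,1]$, the estimate \eqref{theta} shows that its mean over $X_a$ differs from $\Phi(y)$ by at most $\theta$. The same holds for $y'$ and $X_{a'}$.

Let $s\mapsto s'$ be the permutation of $K^{2h}$ that multiplies the entry at $b_h$ on the left by $\tau^{-1}$. Then
\[z_h(s')\,a'=\tau^{-1}\,z_h(s)\,a\,\tau\,,\]
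so this permutation maps $X_a$ onto $X_{a'}$. For $s\in X_a$, choose $m$ with $(z_h(s)a)^m=\tau$. The value of $w_h$ on $(s,y)$ is $z_h(s)a$, so $T_h^m$ takes $(s,y)$ to $(s',y')$. Hence $F(s,y)=F(s',y')$. The means over $X_a$ and $X_{a'}$ therefore agree, which proves \eqref{step}.

By a theorem of Liebeck and Shalev \cite{LS2}, every element of $K$ is a product of $O(\log|K|)=O(\lambda^C)$ conjugates of $t$. So $O(\lambda^C)$ steps as in \eqref{step} turn $(a,b)$ into a pair $(a'',1)$. The automorphism $J_{h+1}$ turns this into $(1,a'')$, and another $O(\lambda^C)$ steps lead to $(1,1)$. In total $\Phi$ changes by $O(\lambda^C\theta)=O(1/\lambda)$. Move the trivial pair to the end by (F1), and repeat with the next pair. After $k$ rounds we reach the trivial string. Hence $\Phi(y)\ge1-k\cdot O(1/\lambda)$. \hfill$\Box$

\begin{thebibliography}{GLLM}
\small

\bibitem[BBS]{BBS} L. Babai, R. Beals, \'A. Seress, On the diameter of the symmetric group: polynomial bounds, Proc. 15th ACM--SIAM Symposium on Discrete Algorithms (2004).

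\bibitem[BGS]{BGS} J. Bourgain, A. Gamburd, P. Sarnak, Markoff triples and strong approximation, C. R. Math. Acad. Sci. Paris 354 (2016).

\bibitem[DS]{DS} F. Deniz, W. Singhof, Representations of the mapping class group of a non-orientable surface, arXiv:1402.4716.

\bibitem[DT]{DT} N. Dunfield, W. Thurston, Finite covers of random 3-manifolds, Invent. Math. 166 (2006).

\bibitem[FM]{FM} B. Farb, D. Margalit, A primer on mapping class groups, Princeton University Press, 2012.

\bibitem[FL]{FL} L. Funar, P. Lochak, Profinite completions of Burnside-type quotients of surface groups, Comm. Math. Phys. 360 (2018).

\bibitem[Go]{Go} W. Goldman, Ergodic theory on moduli spaces, Ann. of Math. 146 (1997).

\bibitem[GLLM]{GLLM} F. Grunewald, M. Larsen, A. Lubotzky, J. Malestein, Arithmetic quotients of the mapping class group, Geom. Funct. Anal. 25 (2015).

\bibitem[GL]{GL} F. Grunewald, A. Lubotzky, Linear representations of the automorphism group of a free group, Geom. Funct. Anal. 18 (2009).

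\bibitem[GuL]{GuL} R. Guralnick, F. L\"ubeck, On $p$-singular elements in Chevalley groups in characteristic $p$, in: Groups and Computation III, de Gruyter, 2001.

\bibitem[KM]{KM} A. Klukowski, V. Markovi\'c, Tangle free permutations and the Putman--Wieland property of random covers, Int. Math. Res. Not. (2024).

\bibitem[LaSe]{LaSe} V. Landazuri, G. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, J. Algebra 32 (1974).

\bibitem[LLS]{LLS} A. Landesman, D. Litt, W. Sawin, Big monodromy for higher Prym representations, Geom. Topol. 29 (2025).

\bibitem[LaSh]{LaSh} M. Larsen, A. Shalev, Characters of symmetric groups: sharp bounds and applications, Invent. Math. 174 (2008).

\bibitem[LT]{LT} M. Larsen, P. H. Tiep, Uniform character bounds for finite classical groups, Ann. of Math. 200 (2024).

\bibitem[LS1]{LS1} M. Liebeck, A. Shalev, The probability of generating a finite simple group, Geom. Dedicata 56 (1995).

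\bibitem[LS2]{LS2} M. Liebeck, A. Shalev, Diameters of finite simple groups: sharp bounds and applications, Ann. of Math. 154 (2001).

\bibitem[LS3]{LS3} M. Liebeck, A. Shalev, Fuchsian groups, finite simple groups and representation varieties, Invent. Math. 159 (2005).

\bibitem[Li]{Li} C. Livingston, Stabilizing surface symmetries, Michigan Math. J. 32 (1985).

\bibitem[Lo1]{Lo1} E. Looijenga, Prym representations of mapping class groups, Geom. Dedicata 64 (1997).

\bibitem[Lo2]{Lo2} E. Looijenga, Arithmetic representations of mapping class groups, arXiv preprint, 2021.

\bibitem[Lu]{Lu} A. Lubotzky, Dynamics of $\mathrm{Aut}(F_n)$ actions on group presentations and representations, arXiv:1109.0155.

\bibitem[Pa]{Pa} I. Pak, What do we know about the product replacement algorithm?, in: Groups and Computation III, de Gruyter, 2001.

\bibitem[St]{St} M. Stukow, A finite presentation for the mapping class group of a nonorientable surface with Dehn twists and one crosscap slide as generators, J. Pure Appl. Algebra 218 (2014).

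\bibitem[Ve]{Ve} T. N. Venkataramana, Image of the Burau representation at $d$-th roots of unity, Ann. of Math. 179 (2014).

\end{thebibliography}

\end{document}
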